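\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\NP}{{\sf NP}}
\newcommand{\sharpP}{\#{\sf P}}
\newcommand{\CMSO}{\mathsf{CMSO}_2}
\newcommand{\cutsim}{\mathrm{cutsim}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\restated}[2]{\medskip\noindent{\bfseries Theorem~\ref{#1} (restated).} {\itshape #2}}

\title{Solving Counting Problems via Sim-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Solving Counting Problems via Sim-Width}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A branch decomposition of a graph has sim-width at most~$w$ if none of its cuts is crossed by an induced matching with $w+1$ edges. Sim-width is bounded for chordal graphs, for cocomparability graphs, and for all classes of bounded mim-width or bounded induced matching treewidth. For a cut of such a decomposition of an $n$-vertex graph, consider the matrix that records which independent sets on the two sides have an independent union. This matrix may have exponentially many distinct rows and columns. We prove that its rank is nevertheless $n^{w^{O(w)}}$.
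From this we derive an algorithmic meta-theorem for sim-width that covers exact weighted counting as well as optimization. Given a decomposition of bounded sim-width, one can evaluate the independence polynomial in polynomial time. One can also count, and optimize over, the induced subgraphs of bounded treewidth with a fixed $\CMSO$ property and the partial homomorphisms to a fixed loopless graph. In particular, the weighted versions of \textsc{Feedback Vertex Set}, \textsc{Odd Cycle Transversal} and \textsc{Vertex Planarization} become polynomial-time solvable. For counting partial homomorphisms we obtain a full complexity dichotomy, in which every hard case is hard already for sim-width~$1$.
\end{abstract}

\section{Introduction}\label{s-intro}

Dynamic programming over a decomposition of a graph is efficient if little needs to be remembered about a partial solution when it is passed across a cut. A width parameter is a condition on cuts that is meant to guarantee this. The weaker the condition, the more graph classes are covered by a single algorithm.

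Mim-width, introduced by Vatshelle~\cite{Va12}, illustrates the benefits. A large family of problems can be solved in polynomial time once a decomposition of bounded mim-width is available~\cite{BV13,BDJ23,BTV13}. Bonomo-Braberman, Brettell, Munaro and Paulusma~\cite{BBMP24} used this to replace a collection of separate algorithms for generalized convex graphs by two bounds on mim-width. They also located these classes in a hierarchy of width parameters, at the top of which lies \emph{sim-width}. In their analysis sim-width occurs only in lower bounds, and there was no algorithmic theorem to which an upper bound could have been applied.

\medskip
\noindent
{\bf Our Focus.}
The question of what can be computed from a decomposition of bounded sim-width has been raised several times~\cite{ABC25,BMPY25,KKST17,MY23}. We look for a general theorem, and we ask it to \emph{count} solutions. An optimization algorithm may discard a partial solution as soon as it has a better one, whereas a counting algorithm must account for all of them. So we first need to understand the linear structure of a cut.

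\medskip
\noindent
{\bf Sim-width.}
Let $G=(V,E)$ be a graph. For $A\subseteq V$, let $\cutsim(A)$ be the largest size of an induced matching of $G$ in which every edge has exactly one end in~$A$. A \emph{branch decomposition} $(T,\delta)$ of $G$ consists of a tree $T$ of maximum degree at most~$3$ and a bijection $\delta$ between $V$ and the leaves of~$T$. Deleting an edge of $T$ splits the leaves, and hence $V$, into two sets $A$ and~$B$. We call $(A,B)$ a \emph{cut} of $(T,\delta)$, and we call $A$ and $B$ \emph{sides}. The \emph{sim-width} of $(T,\delta)$ is the maximum of $\cutsim(A)$ over all sides~$A$, and the sim-width of $G$ is the minimum sim-width of its branch decompositions. \emph{Mim-width} is defined in the same way, except that the edges inside $A$ and inside $B$ are ignored when deciding whether a matching is induced. Thus sim-width never exceeds mim-width. Following~\cite{BBMP24}, the sim-width of a class is \emph{bounded and quickly computable} if decompositions of constant sim-width can be found for its members in polynomial time.

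Kang, Kwon, Str{\o}mme and Telle~\cite{KKST17} introduced sim-width. They showed that chordal graphs and cocomparability graphs have unbounded mim-width, while their sim-width is at most~$1$ and quickly computable.

The algorithms for mim-width rest on the fact that the subsets of one side have only polynomially many neighbourhoods on the other side~\cite{BV13}. This fails for sim-width, even for independent subsets. If an independent set $A$ is joined to a clique $B$ by a perfect matching, then $\cutsim(A)=1$, but all subsets of $A$ have different neighbourhoods in~$B$. After adding a mirror image of this graph, we have exponentially many neighbourhoods in both directions.

\medskip
\noindent
{\bf Sparse Labelling Problems.}
Fix integers $q\geq 1$ and $s\geq 2$. A \emph{labelling} of $G$ is a map $f\colon V\to\{0,1,\dots,q\}$, where label~$0$ means that a vertex is not selected. Write $V_i=f^{-1}(i)$. We say that $f$ is \emph{sparse} if none of $G[V_1],\dots,G[V_q]$ contains $K_{s,s}$ as a subgraph. The edges between different classes may be dense, and $G[V_0]$ is arbitrary. We consider two kinds of conditions on~$f$.
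\begin{itemize}
\item A \emph{degree condition} is given by $i,j\in\{1,\dots,q\}$ and a finite or cofinite set $D$ of non-negative integers. It states that $|N(v)\cap V_j|\in D$ for every $v\in V_i$.
\item A \emph{logical condition} is given by $J\subseteq\{1,\dots,q\}$ and a $\CMSO$ sentence~$\Phi$. It states that the labelled graph induced by $\bigcup_{i\in J}V_i$ has no $K_{s,s}$ subgraph and satisfies~$\Phi$.
\end{itemize}
Here $\CMSO$ is monadic second-order logic with quantification over sets of vertices and sets of edges, modular counting, and a unary predicate for each label.

A \emph{sparse labelling problem} is given by $q$, $s$ and a Boolean combination of such conditions. Its \emph{solutions} are the sparse labellings that satisfy this combination. The input includes integer weights $\lambda(v,i)$, written in binary, for $v\in V$ and $0\leq i\leq q$. If ${\cal S}$ is the set of solutions, then the \emph{counting version} and the \emph{optimization version} ask for
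\[
\sum_{f\in{\cal S}}\ \prod_{v\in V}\lambda(v,f(v))
\qquad\text{and}\qquad
\max_{f\in{\cal S}}\ \sum_{v\in V}\lambda(v,f(v)),
\]
respectively. Lists of permitted labels can be encoded in the weights.

With $q=1$ we can describe independent sets, induced matchings, induced paths, induced forests and induced planar subgraphs. We can also describe the induced subgraphs of treewidth at most a constant that satisfy a fixed $\CMSO$ sentence. With larger $q$ we can describe induced subgraphs that are partitioned into $q$ independent sets, or into $q$ forests. The degree conditions are those of the locally checkable vertex partitioning problems studied for mim-width~\cite{BTV13}, imposed on the selected vertices.

\medskip
\noindent
{\bf Known Results.}
\textsc{Dominating Set} is \NP-complete for chordal graphs, so the algorithms for mim-width do not all extend to sim-width (see~\cite{KKST17}). Munaro and Yang~\cite{MY23} showed that \textsc{List $k$-Colouring} is polynomial-time solvable when a decomposition of bounded sim-width is given. Brettell, Munaro, Paulusma and Yang~\cite{BMPY25} added some variants of this problem. These arguments use the fact that yes-instances have no large clique, and that sim-width then bounds mim-width. They do not apply when a solution may leave out vertices.

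Bergougnoux, Korhonen and Razgon~\cite{BKR23} solved \textsc{Independent Set} in time $n^{O(w\log^2 n)}$ for graphs of sim-width~$w$, with no decomposition given. They also gave polynomial-time algorithms for \textsc{Independent Set} and \textsc{Feedback Vertex Set} on decompositions of bounded \emph{one-sided mim-width}. For this less powerful parameter, the number of neighbourhoods of independent sets is polynomial in at least one direction across each cut.

The \emph{induced matching treewidth} of $G$, introduced by Yolov~\cite{Yo18}, is the least $k$ such that $G$ has a tree decomposition in which no bag meets all edges of an induced matching of size $k+1$. This parameter is also less powerful than sim-width~\cite{BKR23}. Lima et al.~\cite{LMM24} conjectured that, when it is bounded, a maximum-weight induced subgraph of bounded treewidth with a fixed $\CMSO$ property can be found in polynomial time. Bodlaender, Fomin and Korhonen~\cite{BFK25} proved the conjecture.

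Counting has been studied class by class. Independent sets can be counted in polynomial time in chordal graphs~\cite{OUU08}, cocomparability graphs~\cite{DM19} and triad convex graphs~\cite{LC17}. The problem is \sharpP-complete for star convex and comb convex graphs~\cite{LC17}. The first three classes have bounded sim-width and the last two do not~\cite{BBMP24,KKST17}.

\medskip
\noindent
{\bf Our Results.}
We prove two structural theorems. The first provides a small family of \emph{containers} for the independent sets, in each of which a given cut has no edges. (See~\cite{ACP21} for containers in the setting of tree decompositions.)

\begin{theorem}\label{t-cover}
Let $(T,\delta)$ be a branch decomposition of sim-width at most~$w$ of an $n$-vertex graph~$G$, where $w\geq 2$. In time $n^{w^{O(w)}}$ we can compute a family ${\cal U}$ of vertex sets such that, for every cut $(A,B)$ and every independent set~$I$, there is a set $U\in{\cal U}$ with $I\subseteq U$ and no edge between $U\cap A$ and $U\cap B$.
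\end{theorem}

\noindent
The containers overlap, so Theorem~\ref{t-cover} does not allow us to count. The \emph{independence matrix} $M$ of a cut $(A,B)$ has a row for each independent set $X\subseteq A$ and a column for each independent set $Y\subseteq B$. The entry $M(X,Y)$ is $1$ if $X\cup Y$ is independent and $0$ otherwise. Our main structural result bounds its rank.

\begin{theorem}\label{t-rank}
Let $(T,\delta)$ be a branch decomposition of sim-width at most~$w$ of an $n$-vertex graph~$G$, where $w\geq 2$. The independence matrix $M$ of every cut has rank $n^{w^{O(w)}}$ over every field. More precisely, $M(X,Y)=\langle\phi(X),\psi(Y)\rangle$ for integer vectors $\phi(X)$ and $\psi(Y)$ of length $n^{w^{O(w)}}$, where $\phi(X)$ can be computed in time $n^{w^{O(w)}}$.
\end{theorem}

\noindent
An induced matching with $w$ edges across a cut gives a non-singular submatrix of order $2^w$, namely a Kronecker power of $\bigl(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\bigr)$. Hence sim-width controls the rank from both sides.

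\begin{corollary}\label{c-rank}
In a branch decomposition of sim-width exactly $w\geq 2$, the largest rank of an independence matrix lies between $2^w$ and $n^{w^{O(w)}}$.
\end{corollary}

\noindent
{\bf Algorithmic Consequences.}
From Theorem~\ref{t-rank} we obtain the following meta-theorem.

\begin{theorem}\label{t-meta}
For every sparse labelling problem and every fixed~$w$, the counting version and the optimization version can be solved in polynomial time if a branch decomposition of sim-width at most~$w$ is given.
\end{theorem}

\noindent
Thus, for every class whose sim-width is bounded and quickly computable, we can evaluate the multivariate independence polynomial in polynomial time. This gives a common reason for the tractability results of~\cite{DM19,LC17,OUU08} on counting independent sets. We can also count feedback vertex sets, induced matchings, induced paths and induced planar subgraphs, and by interpolation we can count those of any prescribed size. The optimization version covers, besides \textsc{Independent Set}, the weighted versions of \textsc{Feedback Vertex Set}, \textsc{Odd Cycle Transversal}, \textsc{Vertex Planarization}, \textsc{Induced Matching} and \textsc{Longest Induced Path}.

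For induced matching treewidth no decomposition needs to be supplied. So the polynomial-time result of~\cite{BFK25} extends to counting, and to solutions with dense parts.

\begin{corollary}\label{c-mu}
Both versions of every sparse labelling problem are polynomial-time solvable for every graph class of bounded induced matching treewidth.
\end{corollary}

\noindent
Neither restriction in the definition of a sparse labelling problem can simply be dropped. We cannot impose degree conditions on the unselected vertices, since counting maximal independent sets is \sharpP-complete for chordal graphs~\cite{OUU08}. The need for sparsity is shown by our last result. Let $H$ be a graph on $\{1,\dots,q\}$, possibly with loops. A \emph{partial $H$-colouring} of $G$ is a labelling $f$ such that $f(u)f(v)\in E(H)$ for every edge $uv$ with $f(u),f(v)\neq 0$. Let \textsc{\#Partial $H$-Colouring} be the corresponding weighted counting problem.

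\begin{theorem}\label{t-dich}
If every vertex of $H$ with a loop is adjacent to all vertices of~$H$, then \textsc{\#Partial $H$-Colouring} is polynomial-time solvable for every class whose sim-width is bounded and quickly computable. Otherwise it is \sharpP-hard for split graphs, even if a branch decomposition of sim-width at most~$1$ is given.
\end{theorem}

\noindent
{\bf Outline.}
Sections~\ref{s-cover}--\ref{s-dich} contain the proofs of Theorems~\ref{t-cover}--\ref{t-dich}, in this order. In Section~\ref{s-cover} we measure the length of the shortest description of a container. We show that if it is long for one cut, then a large induced matching crosses some \emph{other} cut. In Section~\ref{s-rank} we turn overlapping containers into an exact linear identity, by a signed count over the decomposition tree. In Section~\ref{s-meta} we show that the rank bound passes to all sparse labelling problems, and we run a dynamic programme on linear combinations of partial solutions. Open problems are in Section~\ref{s-final}.

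\medskip
\noindent
{\bf Preliminaries.}
The input graph $G=(V,E)$ is finite and simple, with $n\geq 2$ vertices. For $Z\subseteq V$ we put $N(Z)=\bigcup_{z\in Z}N(z)$; note that this set may intersect~$Z$. Two sets $X$ and $Y$, not necessarily disjoint, are \emph{anticomplete} if $X\cap N(Y)=\varnothing$. This relation is symmetric. For a statement $P$, the number $[P]$ is $1$ if $P$ holds and $0$ otherwise.

In Sections~\ref{s-cover}--\ref{s-meta} we fix a branch decomposition $(T,\delta)$ of $G$ of sim-width at most~$w$, where $w\geq 2$. We suppress the nodes of degree~$2$, so $T$ has $O(n)$ edges. Every one-element subset of $V$ is a side. For a subtree $S$ of~$T$, we let $V_S$ be the set of vertices $v$ with $\delta(v)$ in~$S$. A \emph{boundary edge} of $S$ is an edge of $T$ with exactly one end in~$S$. If $S$ has $b$ boundary edges, then $V_S$ is an intersection of $b$ sides, and hence $\cutsim(V_S)\leq bw$.

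\section{The Proof of Theorem~\ref{t-cover}}\label{s-cover}

For mim-width, the neighbourhood of a set across a cut equals that of a small subset~\cite{BV13}. Our first lemma is a colourful substitute for this fact. A different colourful statement about induced matchings appears in~\cite{PYZ25}.

\begin{lemma}\label{l-colourful}
Let $k\geq 1$, let $Q\subseteq V$ satisfy $\cutsim(Q)\leq k$, and let $X\subseteq Q$ be independent. Let $Z_0,\dots,Z_k\subseteq V\setminus Q$ be pairwise disjoint and pairwise anticomplete. Then there are an index $i$ and a set $R\subseteq X$ with $|R|\leq k(k+1)$ and $N(R)\cap Z_i=N(X)\cap Z_i$.
\end{lemma}

\begin{proof}
For each $i$, let $R_i$ be a smallest subset of $X$ with $N(R_i)\cap Z_i=N(X)\cap Z_i$. Suppose that $|R_i|>k(k+1)$ for every~$i$. If $K\subseteq X$ and $|K|\leq k$, then at most $k$ vertices $x\in R_i$ satisfy $N(x)\cap Z_i\subseteq N(K)$. Otherwise we could replace these vertices by $K$ and make $R_i$ smaller.

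Choose $x_i\in R_i$ uniformly at random, independently for $i=0,\dots,k$. For each~$i$, the probability that $N(x_i)\cap Z_i\subseteq N(\{x_j: j\neq i\})$ is at most $k/|R_i|<1/(k+1)$. So there is a choice for which none of these inclusions holds. Then each $x_i$ has a neighbour $z_i\in Z_i$ that is adjacent to no $x_j$ with $j\neq i$. In particular, the $x_i$ are distinct. As $X$ is independent and the $Z_i$ are disjoint and anticomplete, the edges $x_iz_i$ form an induced matching. This contradicts $\cutsim(Q)\leq k$. \qed
\end{proof}

\noindent
We now define the sets from which the containers are taken. An \emph{expression} is built from $\varnothing$ and the sides of $(T,\delta)$ by complementation in~$V$, union, intersection and the operation $Z\mapsto N(Z)$. Its \emph{length} is the total number of occurrences of sides and of~$N$. The \emph{cost} of a set $Z\subseteq V$ is the least length of an expression with value~$Z$. Thus $\cost(Z)\leq|Z|$, complementation preserves cost, cost is subadditive under union and intersection, and $\cost(N(Z))\leq\cost(Z)+1$. After trivial simplifications, an expression of length at most $c$, where $c\geq 1$, has $O(c)$ symbols from an alphabet of size $O(n)$. So the sets of cost at most $c$ can be listed in time $n^{O(c)}$.

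For anticomplete sets $X$ and $Y$, let
\[
\kappa(X,Y)=\min\{\cost(Z)\;:\; X\subseteq Z \text{ and } Z \text{ is anticomplete to } Y\}.
\]
This function is non-decreasing in both arguments. It satisfies
\begin{equation}\label{e-kappa}
\kappa(X,\varnothing)=0,\qquad \kappa(X,\{y\})\leq 2,\qquad \kappa(X,Y\cup Y')\leq\kappa(X,Y)+\kappa(X,Y'),
\end{equation}
as we see by taking $V$, the set $V\setminus N(\{y\})$ and the intersection of two optimal sets, respectively.

For the rest of this section, let $k=2w$ and fix an independent set~$I$. A \emph{region} is a set $V_S$, where $S$ is a subtree of $T$ with at most two boundary edges. Every region $Q$ satisfies $\cost(Q)\leq 2$ and $\cutsim(Q)\leq k$. The next lemma says that if several parts of $I$ are cheap to separate from each other, then one of them is cheap to separate from any further part.

\begin{lemma}\label{l-pairs}
Let $X,Y_0,\dots,Y_k$ be subsets of $I$ that lie in pairwise disjoint regions $Q,Q_0,\dots,Q_k$, respectively. If $\kappa(Y_i,Y_j)\leq c$ whenever $i<j$, then $\kappa(X,Y_i)\leq kc+k^2+2k+4$ for some~$i$.
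\end{lemma}

\begin{proof}
For $i<j$, let $Z_{ij}\supseteq Y_i$ be a set of cost at most $c$ that is anticomplete to~$Y_j$, and let $Z_{ji}=V\setminus N(Z_{ij})$. Then $Z_{ji}\supseteq Y_j$. Put $Z_i=Q_i\cap\bigcap_{j\neq i}Z_{ij}$. We have $Y_i\subseteq Z_i$ and $\cost(Z_i)\leq k(c+1)+2$. The sets $Z_i$ avoid $Q$, and they are pairwise disjoint and pairwise anticomplete.

Take $i$ and $R$ from Lemma~\ref{l-colourful}. The set $Z'=Z_i\setminus N(R)$ is anticomplete to~$X$, and it contains $Y_i$ because $R\cup Y_i\subseteq I$. Hence $V\setminus N(Z')$ contains $X$ and is anticomplete to~$Y_i$. Its cost is at most $k(c+1)+2+k(k+1)+2$. \qed
\end{proof}

\noindent
We will apply Lemma~\ref{l-pairs} with a decreasing sequence of thresholds. Let $c_k=2k+3$ and $m_k=1$. For $i=k-1,\dots,0$, let
\[
b_i=kc_{i+1}+k^2+2k+4,\qquad c_i=(k+1)(b_i+2)+2k+3,\qquad m_i=km_{i+1}+1.
\]
Both $c_0$ and $m_0$ are $w^{O(w)}$.

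\begin{lemma}\label{l-few}
Let $Q_0$ be a region and let $X_0\subseteq I\cap Q_0$. Let ${\cal F}_0$ be a family of pairwise disjoint regions, all disjoint from~$Q_0$, such that $\kappa(X_0,I\cap Q)>c_0$ for every $Q\in{\cal F}_0$. Then $|{\cal F}_0|<m_0$.
\end{lemma}

\begin{proof}
Suppose that $|{\cal F}_0|\geq m_0$, and put $Y_0^Q=I\cap Q$ for $Q\in{\cal F}_0$. We construct regions $Q_i$, sets $X_i\subseteq I\cap Q_i$, families ${\cal F}_i$ and sets $Y_i^Q\subseteq I\cap Q$ such that, for $i=0,\dots,k$,
\begin{equation}\label{e-hard}
|{\cal F}_i|\geq m_i\qquad\text{and}\qquad \kappa(X_i,Y_i^Q)>c_i\ \text{ for every } Q\in{\cal F}_i .
\end{equation}
In each step we will have $Q_{i+1}\in{\cal F}_i$ and ${\cal F}_{i+1}\subseteq{\cal F}_i\setminus\{Q_{i+1}\}$. So the regions $Q_0,\dots,Q_i$ and the members of ${\cal F}_i$ are pairwise disjoint.

Assume that \eqref{e-hard} holds for some $i<k$. For each $Q\in{\cal F}_i$, let $Y_{i+1}^Q$ be an inclusion-minimal subset of $Y_i^Q$ with $\kappa(X_i,Y_{i+1}^Q)>b_i$. It exists because $c_i\geq b_i$. By minimality and~\eqref{e-kappa},
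\begin{equation}\label{e-window}
b_i<\kappa(X_i,Y_{i+1}^Q)\leq b_i+2\qquad\text{for every } Q\in{\cal F}_i .
\end{equation}
For distinct $Q,Q'\in{\cal F}_i$, draw an arc from $Q$ to $Q'$ if $\kappa(Y_{i+1}^Q,Y_{i+1}^{Q'})>c_{i+1}$.

Suppose that every region has fewer than $m_{i+1}$ out-neighbours. Repeatedly pick a remaining region and delete it together with its out-neighbours. As $|{\cal F}_i|>km_{i+1}$, we pick at least $k+1$ regions, and there is no arc from any of them to a later one. By Lemma~\ref{l-pairs}, one of them satisfies $\kappa(X_i,Y_{i+1}^Q)\leq b_i$, contrary to~\eqref{e-window}. So some $Q_{i+1}\in{\cal F}_i$ has at least $m_{i+1}$ out-neighbours. Let ${\cal F}_{i+1}$ be the set of these out-neighbours, and let $X_{i+1}=Y_{i+1}^{Q_{i+1}}$. Then \eqref{e-hard} holds for $i+1$, which completes the construction.

Choose $Q\in{\cal F}_k$ and write $Y_i=Y_i^Q$, so $Y_0\supseteq\dots\supseteq Y_k$. Put $L_k=\varnothing$ and
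\[
L_i=Y_{i+1}\cup X_{i+1}\cup\dots\cup X_k\qquad\text{for } i<k.
\]
For $j>i$ we have $Q_j\in{\cal F}_i$ and $X_j=Y_j^{Q_j}\subseteq Y_{i+1}^{Q_j}$. So \eqref{e-kappa} and \eqref{e-window} give $\kappa(X_i,L_i)\leq(k+1)(b_i+2)$ for $i<k$. Also $\kappa(X_k,L_k)=0$. Hence, for every~$i$, there is a set $Z_i\supseteq X_i$ that is anticomplete to $L_i$ and has cost at most $c_i-2k-3$.

For $i=0,\dots,k$ in turn, we now choose adjacent vertices $a_i\in Z_i\cap Q_i$ and $y_i\in Y_i$. Given the earlier choices, let
\[
Z_i'=(Z_i\cap Q_i)\setminus N(\{a_0,y_0,\dots,a_{i-1},y_{i-1}\}).
\]
For $h<i$, the vertex $a_h$ has no neighbour in $X_i$ because $X_i\subseteq L_h$, and $y_h$ has none because $I$ is independent. So $X_i\subseteq Z_i'$. Moreover,
\[
\cost(Z_i')\leq (c_i-2k-3)+2+(2k+1)=c_i<\kappa(X_i,Y_i).
\]
Therefore $Z_i'$ is not anticomplete to~$Y_i$. We take an edge $a_iy_i$ with $a_i\in Z_i'$ and $y_i\in Y_i$.

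Let $h<i$. By the definition of $Z_i'$, the vertex $a_i$ is adjacent to neither $a_h$ nor~$y_h$. The vertex $y_i$ is not adjacent to $y_h$, as both lie in~$I$. It is not adjacent to $a_h$ either, as $y_i\in Y_{h+1}\subseteq L_h$. In particular $y_i\neq y_h$, and $a_i\neq a_h$ since they lie in disjoint regions. So $a_0y_0,\dots,a_ky_k$ is an induced matching, and each of its edges has exactly one end in~$Q$. This contradicts $\cutsim(Q)\leq k$. \qed
\end{proof}

\noindent
We obtain the following more precise form of Theorem~\ref{t-cover}.

\begin{theorem}\label{t-cost}
There is a constant $c^*=w^{O(w)}$ such that, for every cut $(A,B)$ and every independent set~$I$, there is a set $U\supseteq I$ of cost at most $c^*$ with $U\cap A$ anticomplete to $U\cap B$.
\end{theorem}

\begin{proof}
Let $T_A$ and $T_B$ be the two subtrees of $T$ that define the cut, and let $X=I\cap A$. We claim that $\kappa(X,I\cap B)\leq 6c_0m_0$. Suppose not. Call a subtree $S$ of $T_B$ \emph{heavy} if $\kappa(X,I\cap V_S)>c_0$. Then $T_B$ is heavy. Partition the nodes of $T_B$ into as many heavy subtrees as possible, and let $m$ be their number.

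Let $S$ be one of these subtrees. Deleting any edge of $S$ leaves a component that is not heavy, and we orient the edge away from such a component. Let $u$ be a sink of this orientation. No component of $S-u$ is heavy, and there are at most three of them. If $u$ is a leaf of~$T$, then there is at most one. So \eqref{e-kappa} gives $\kappa(X,I\cap V_S)\leq\max\{3c_0,c_0+2\}=3c_0$. Summing over all parts, we find that $m>2m_0$.

Contract $T_A$ and each of the $m$ parts to a single node. In the resulting tree, the number of nodes of degree at least~$3$ is at most the number of leaves minus~$2$. So at least $m/2>m_0$ of the parts have at most two boundary edges. They define pairwise disjoint regions, which contradicts Lemma~\ref{l-few} with $Q_0=A$ and $X_0=X$. This proves the claim.

Let $Z\supseteq X$ be anticomplete to $I\cap B$ and have cost at most $6c_0m_0$. Then $U=(Z\cap A)\cup(B\setminus N(Z\cap A))$ has the required properties, with $c^*=12c_0m_0+4$. \qed
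\end{proof}

\restated{t-cover}{Let $(T,\delta)$ be a branch decomposition of sim-width at most~$w$ of an $n$-vertex graph~$G$, where $w\geq 2$. In time $n^{w^{O(w)}}$ we can compute a family ${\cal U}$ of vertex sets such that, for every cut $(A,B)$ and every independent set~$I$, there is a set $U\in{\cal U}$ with $I\subseteq U$ and no edge between $U\cap A$ and $U\cap B$.}

\begin{proof}
Let ${\cal U}$ consist of all sets of cost at most $c^*$, and apply Theorem~\ref{t-cost}. \qed
\end{proof}

\section{The Proof of Theorem~\ref{t-rank}}\label{s-rank}

Fix a cut $(A,B)$, let $T_B$ be the subtree of $T$ on the side of~$B$, and fix an independent set $Y\subseteq B$. All functions in this section map the independent subsets $X$ of $A$ to the integers. For $Z,Z'\subseteq V$, define
\[
\phi_{Z,Z'}(X)=[\,Z\subseteq N(X)\text{ and }Z'\cap N(X)=\varnothing\,].
\]
A function has \emph{degree at most~$d$} if it is an integer linear combination of functions $\phi_{Z,Z'}$ in which $Z$ and $Z'$ have cost at most~$d$. Constant functions have degree~$0$. Degree is subadditive under multiplication, because $\phi_{Z,Z'}\phi_{W,W'}=\phi_{Z\cup W,Z'\cup W'}$.

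For $Q\subseteq B$, let $g_Q(X)=[\,N(X)\cap Y\cap Q=\varnothing\,]$. Then $g_B$ is the column of $Y$ in the independence matrix, and our aim is to bound its degree. Let
\[
{\cal I}_d(Q)=\{f\;:\; fg_{Q'}\text{ has degree at most } d \text{ for every } Q'\subseteq Q\}.
\]
Informally, a member of ${\cal I}_d(Q)$ is a signed sum of cases, in each of which the interaction between $X$ and $Y\cap Q$ has a short description.

Each ${\cal I}_d(Q)$ is an additive group. It is contained in ${\cal I}_d(\varnothing)$, the group of all functions of degree at most~$d$. We also have
\begin{equation}\label{e-ideal}
{\cal I}_d(Q_1)\cdot{\cal I}_{d'}(Q_2)\subseteq{\cal I}_{d+d'}(Q_1\cup Q_2)
\qquad\text{and}\qquad
1\in{\cal I}_1(Q)\ \text{ if } |Q|\leq 1 .
\end{equation}
The first statement holds because $g_{Q'}=g_{Q'\cap Q_1}g_{Q'\cap Q_2}$ for $Q'\subseteq Q_1\cup Q_2$. The second holds because $g_{Q'}=\phi_{\varnothing,Y\cap Q'}$.

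For a set $P$ of edges of $T_B$, let $\Sigma_d(P)$ be the sum of the groups ${\cal I}_d(V_S)$ over all components $S$ of $T_B-P$. We first consider sets $P$ of size~$w$.

\begin{lemma}\label{l-base}
There is a constant $d^*=w^{O(w)}$ such that $1\in\Sigma_{d^*}(P)$ for every set $P$ of $w$ edges of~$T_B$.
\end{lemma}

\begin{proof}
For each $e\in P$, apply Theorem~\ref{t-cost} to the independent set $Y$ and the cut defined by~$e$, and let $U_e\supseteq Y$ be the resulting set. Let $S_0,\dots,S_w$ be the components of $T_B-P$, and put $Z_i=V_{S_i}\cap\bigcap_{e\in P}U_e$. Then $Y\cap V_{S_i}\subseteq Z_i$ and $\cost(Z_i)\leq wc^*+w+1$. Any two components are separated by an edge of~$P$, so the sets $Z_i$ are pairwise disjoint and pairwise anticomplete.

Let ${\cal W}_i$ be the set of all distinct sets $N(R)\cap Z_i$ with $R\subseteq A$ and $|R|\leq w(w+1)$, and let
\[
f_i(X)=[\,N(X)\cap Z_i\in{\cal W}_i\,]=\sum_{W\in{\cal W}_i}\phi_{W,Z_i\setminus W}(X).
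\]
For $W\in{\cal W}_i$, both $W$ and $Z_i\setminus W$ have cost at most $d=wc^*+(w+1)^2+1$. If $Q'\subseteq V_{S_i}$, then $f_ig_{Q'}$ is the same sum restricted to the sets $W$ that avoid $Y\cap Q'$. Hence $f_i\in{\cal I}_d(V_{S_i})$.

By Lemma~\ref{l-colourful} with $Q=A$ and $k=w$, for every $X$ there is an $i$ with $f_i(X)=1$. Therefore $1=\sum_{i=0}^w f_i\prod_{h<i}(1-f_h)$. By~\eqref{e-ideal}, the term with index $i$ lies in ${\cal I}_{(w+1)d}(V_{S_i})$. So we can take $d^*=(w+1)d$. \qed
\end{proof}

\noindent
Next we remove the edges of $P$ one at a time. The argument is a signed count in the spirit of Sperner's lemma. It is an algebraic form of the fact that, for every orientation of a tree, the numbers $1-\mathrm{outdeg}(u)$ add up to~$1$.

\begin{lemma}\label{l-step}
Let $d\geq 1$ and let $P$ be a set of edges of~$T_B$. If $1\in\Sigma_d(P\cup\{e\})$ for every edge $e$ of $T_B$ outside~$P$, then $1\in\Sigma_{3d+1}(P)$.
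\end{lemma}

\begin{proof}
Choose a component $S$ of $T_B-P$. If $S$ has only one node, then $1\in{\cal I}_1(V_S)$ and we are done. So assume that $S$ has an edge. For an integer~$r$, let ${\cal J}_r$ be the sum of the groups ${\cal I}_r(V_{S'})$ over the other components $S'$ of $T_B-P$, with ${\cal J}_r=\{0\}$ if there are none. By~\eqref{e-ideal}, the product of a member of ${\cal J}_r$ and a function of degree at most $r'$ lies in ${\cal J}_{r+r'}$.

For an edge $uv$ of~$S$, let $S_{uv}$ be the component of $S-uv$ that contains~$u$. By assumption we can write
\[
1=a_{uv}+a_{vu}+h_{uv},
\]
where $a_{uv}\in{\cal I}_d(V_{S_{uv}})$, $a_{vu}\in{\cal I}_d(V_{S_{vu}})$ and $h_{uv}=h_{vu}\in{\cal J}_d$.

Let $u$ be a node of~$S$, and let $\Gamma$ be the set of its at most three neighbours in~$S$. Define
\[
e_u=1-\sum_{v\in\Gamma}a_{uv}
=\prod_{v\in\Gamma}(1-a_{uv})\;-\sum_{L\subseteq\Gamma,\ |L|\geq 2}(-1)^{|L|}\prod_{v\in L}a_{uv}.
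\]
We show that $e_u\in\Sigma_{3d+1}(P)$. For distinct $v,v'\in\Gamma$, the subtrees $S_{uv}$ and $S_{uv'}$ together cover~$S$. So every product with $|L|\geq 2$ lies in ${\cal I}_{3d}(V_S)$. The first product equals $\prod_{v\in\Gamma}(a_{vu}+h_{uv})$, which differs from $\prod_{v\in\Gamma}a_{vu}$ by a member of ${\cal J}_{3d}$. The subtrees $S_{vu}$ with $v\in\Gamma$ cover all nodes of $S$ except~$u$, and $u$ corresponds to at most one vertex of~$G$. By both parts of~\eqref{e-ideal}, we get $\prod_{v\in\Gamma}a_{vu}\in{\cal I}_{3d+1}(V_S)$. Hence $e_u\in\Sigma_{3d+1}(P)$.

Finally, the tree $S$ has one more node than it has edges, so
\[
\sum_{u}e_u=|E(S)|+1-\sum_{uv\in E(S)}(a_{uv}+a_{vu})=1+\sum_{uv\in E(S)}h_{uv}.
\]
All $e_u$ and all $h_{uv}$ lie in the group $\Sigma_{3d+1}(P)$, and therefore so does~$1$. \qed
\end{proof}

\restated{t-rank}{Let $(T,\delta)$ be a branch decomposition of sim-width at most~$w$ of an $n$-vertex graph~$G$, where $w\geq 2$. The independence matrix $M$ of every cut has rank $n^{w^{O(w)}}$ over every field. More precisely, $M(X,Y)=\langle\phi(X),\psi(Y)\rangle$ for integer vectors $\phi(X)$ and $\psi(Y)$ of length $n^{w^{O(w)}}$, where $\phi(X)$ can be computed in time $n^{w^{O(w)}}$.}

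\begin{proof}
Let $d_w=d^*$ and $d_j=3d_{j+1}+1$ for $j<w$. By Lemmas~\ref{l-base} and~\ref{l-step} and downward induction on~$j$, we have $1\in\Sigma_{d_j}(P)$ for every set $P$ of $j$ edges of~$T_B$. For $j=0$ this says that $1\in{\cal I}_{d_0}(B)$. So $g_B$ has degree at most $d_0=w^{O(w)}$.

Let $\phi(X)$ be the vector of all values $\phi_{Z,Z'}(X)$, where $Z$ and $Z'$ have cost at most~$d_0$. This vector does not depend on~$Y$, and it can be computed in time $n^{O(d_0)}$. Let $\psi(Y)$ be the vector of coefficients in an expansion of~$g_B$. Then $M(X,Y)=g_B(X)=\langle\phi(X),\psi(Y)\rangle$. As this identity holds over the integers, it bounds the rank over every field. \qed
\end{proof}

\section{The Proof of Theorem~\ref{t-meta}}\label{s-meta}

We fix $w$ and a sparse labelling problem, with solution set~${\cal S}$. Constants and polynomial bounds in this section may depend on both. We use the following known results.

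\begin{lemma}[\cite{BMPY25}]\label{l-tw}
For all $s$ and $w$ there is an integer $t$ such that every graph of sim-width at most $w$ with no $K_{s,s}$ subgraph has treewidth at most~$t$.
\end{lemma}

\begin{lemma}[\cite{Bo96,Co90}, see also~\cite{Ma04}]\label{l-logic}
\begin{enumerate}
\item[(i)] For fixed $t$, we can test in polynomial time whether a labelled graph has treewidth at most $t$ and, if so, evaluate a fixed $\CMSO$ formula on it.
\item[(ii)] For every $\CMSO$ sentence $\Phi$ and every $b\geq 0$ there is a finite set $\Theta$ of $\CMSO$ formulas in $b$ free vertex variables with the following property. Suppose that a labelled graph $F$ is the union of two induced subgraphs $F_1$ and $F_2$ whose common vertices are $v_1,\dots,v_b$. Then whether $F$ satisfies $\Phi$ depends only on which formulas of $\Theta$ hold for $(v_1,\dots,v_b)$ in~$F_1$, and which hold in~$F_2$.
\end{enumerate}
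\end{lemma}

\noindent
In (ii), we call the set of formulas of $\Theta$ that hold in $F_i$ the \emph{type} of~$F_i$. We fix $t$ as in Lemma~\ref{l-tw}, and call a set $X\subseteq V$ \emph{light} if $G[X]$ has treewidth at most~$t$. Sim-width does not increase under taking induced subgraphs, so $X$ is light whenever $G[X]$ has no $K_{s,s}$ subgraph. Subsets of light sets are light, and a light set can be split greedily into $t+1$ independent sets. By Lemma~\ref{l-logic}(i), we can test membership in ${\cal S}$ in polynomial time.

Let $p$ be a prime; running times below are polynomial in $n$ and~$p$. We call a function $\mu\colon{\cal X}\times{\cal Y}\to\mathbb{F}_p$ \emph{compressible} if $\mu(x,y)=\langle\phi(x),\psi(y)\rangle$ for vectors over $\mathbb{F}_p$ of length polynomial in~$n$, where $\phi(x)$ can be computed in polynomial time. We never need to compute~$\psi$. We use the following rules without further mention.
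\begin{itemize}
\item Every function of $y$ alone is compressible, and so is every polynomial-time computable function of $x$ alone.
\item Linear combinations of polynomially many compressible functions are compressible (concatenate the vectors). So are products of a constant number of them (take tensor products).
\item We may substitute a polynomial-time computable function of $x$ for~$x$, and any function of $y$ for~$y$.
\item We may extend a compressible function on ${\cal X}'\times{\cal Y}'$ by zero to ${\cal X}\times{\cal Y}$, if membership in ${\cal X}'$ can be tested in polynomial time.
\end{itemize}
If $\mu$ is compressible, then we can \emph{shorten} a linear combination $\sum_i\alpha_i\,\mu(x_i,\cdot)$. To do so, we choose a basis among the vectors $\phi(x_i)$ and express $\sum_i\alpha_i\phi(x_i)$ in that basis. This leaves the function of $y$ unchanged, and the number of terms becomes at most the length of~$\phi$.

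Fix a cut $(A,B)$.

\begin{lemma}\label{l-tests}
The following functions of light sets $X\subseteq A$ and $Y\subseteq B$ are compressible:
\[
[\,X\text{ is anticomplete to }Y\,],\qquad [\,Y\subseteq N(X)\,],\qquad [\,X\subseteq N(Y)\,].
\]
\end{lemma}

\begin{proof}
Denote the first function by $a(X,Y)$. Split $X$ and $Y$ into independent sets $X_0,\dots,X_t$ and $Y_0,\dots,Y_t$. Then $a(X,Y)=\prod_{i,j}M(X_i,Y_j)$, which is compressible by Theorem~\ref{t-rank}. Write $a(X,Y)=\langle\phi(X),\psi(Y)\rangle$.

By inclusion--exclusion, $[\,Y\subseteq N(X)\,]=\sum_{Y'\subseteq Y}(-1)^{|Y'|}a(X,Y')$. So for the second function we can keep $\phi$ and change only~$\psi$.

The third function equals $\prod_{x\in X}(1-a(\{x\},Y))$, and we have $a(X',Y)\,a(\{x\},Y)=a(X'\cup\{x\},Y)$. Given~$X$, we multiply out the factors one at a time. We keep the partial product as a linear combination of functions $a(X',\cdot)$ with $X'\subseteq X$, and shorten it after each step. In polynomial time this gives $[\,X\subseteq N(Y)\,]=\sum_i\alpha_i\,a(X_i',Y)$ for all light~$Y$. The vector $\sum_i\alpha_i\phi(X_i')$ is the required vector for~$X$. \qed
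\end{proof}

\noindent
For a labelling $f$ of $A$ and a labelling $g$ of~$B$, let $f\cup g$ be the combined labelling of~$V$. A labelling is \emph{light} if each of its classes with a non-zero label is light. In the next two lemmas we assign to each pair $(f,g)$ a \emph{unique} certificate of constant size that can be verified by the tests of Lemma~\ref{l-tests}. We then sum over all certificates. For degree conditions, the certificate is a canonical version of the representatives used for mim-width in~\cite{BV13,BTV13}.

\begin{lemma}\label{l-degree}
For every degree condition, the function $[\,f\cup g\text{ satisfies the condition}\,]$ of light labellings $f$ and $g$ is compressible.
\end{lemma}

\begin{proof}
Identify $V$ with $\{1,\dots,n\}$, and write $X_{<r}$ and $X_{>r}$ for the elements of $X$ below and above~$r$. Let $X$ and $Y$ be light sets on opposite sides of the cut, in either order. Call $R\subseteq X$ \emph{admissible} if $N(R)\cap Y=N(X)\cap Y$. Let $\rep(X,Y)$ be the admissible set $R$ with the least value of $\sum_{r\in R}2^r$.

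This set is inclusion-minimal, so each of its vertices $r$ has a neighbour $y_r\in Y$ that is adjacent to none of its other vertices. Colour $G[X]$ and $G[Y]$ properly with $t+1$ colours each. The edges $ry_r$ whose ends receive a given pair of colours form an induced matching. Hence $|\rep(X,Y)|\leq(t+1)^2w$.

We claim that $\rep(X,Y)=R$ if and only if
\begin{enumerate}
\item[(a)] $R\subseteq X$, and $X$ is anticomplete to $Y\setminus N(R)$; and
\item[(b)] $Y\cap N(R)\not\subseteq N(X_{<r}\cup R_{>r})$ for every $r\in R$.
\end{enumerate}
Indeed, (a) says that $R$ is admissible. Given this, (b) says that none of the sets $X_{<r}\cup R_{>r}$ is admissible. These sets have a smaller value than~$R$, so (b) is necessary. Conversely, let $R'\subseteq X$ have a smaller value than~$R$. The largest element $r$ in which $R$ and $R'$ differ lies in~$R$, so $R'\subseteq X_{<r}\cup R_{>r}$. By (b), the set $R'$ is not admissible. This proves the claim. By Lemma~\ref{l-tests}, the function $[\,\rep(X,Y)=R\,]$ is therefore compressible for every set $R$ of size at most $(t+1)^2w$, whichever side contains~$X$.

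Let the condition be given by $i$, $j$ and~$D$. Choose $d\geq 1$ such that $D$ contains all or none of the integers that are at least~$d$. For $\ell=1,\dots,d$, let
\[
R_\ell=\rep\bigl(X\setminus(R_1\cup\dots\cup R_{\ell-1}),\,Y\bigr),
\]
and call $(R_1,\dots,R_d)$ the \emph{certificate} of $(X,Y)$. There are polynomially many possible certificates. The indicator that $(X,Y)$ has a given certificate is a product of $d$ compressible functions. Let $R=R_1\cup\dots\cup R_d$. If $y\in Y$ has a neighbour in $X\setminus R$, then it has one in each of the disjoint sets~$R_\ell$. So
\[
\min\{d,|N(y)\cap X|\}=\min\{d,|N(y)\cap R|\}\qquad\text{for every } y\in Y .
\]

Once the certificate of $(f^{-1}(j),g^{-1}(i))$ is fixed, whether the condition holds at all vertices of $g^{-1}(i)$ thus depends on $g$ alone. Likewise, once the certificate of $(g^{-1}(j),f^{-1}(i))$ is fixed, whether it holds at all vertices of $f^{-1}(i)$ can be computed from $f$ alone. We multiply these two indicators by the indicators of the two certificates, and sum over all pairs of certificates. \qed
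\end{proof}

\begin{lemma}\label{l-logical}
For every logical condition, the function $[\,f\cup g\text{ satisfies the condition}\,]$ is compressible.
\end{lemma}

\begin{proof}
Let the condition be given by $J$ and~$\Phi$. We may assume that $\Phi$ itself states that there is no $K_{s,s}$ subgraph. Let $X=f^{-1}(J)$ and $Y=g^{-1}(J)$. The condition fails unless $X\cup Y$ is light, so we may restrict attention to pairs $(f,g)$ for which $X$ and $Y$ are light.

Order the edges $xy$ with $x\in A$ and $y\in B$ first by $x$ and then by~$y$. Build the \emph{greedy matching} of $(X,Y)$ by repeatedly taking the first edge between the unmatched vertices of $X$ and those of~$Y$. Suppose that $X\cup Y$ is light. Take the subgraph induced by the matched vertices and contract the matching edges. The result has treewidth at most~$t$, so it is $(t+1)$-colourable, and each colour class corresponds to an induced matching across the cut. Hence the condition fails if the greedy matching has more than $(t+1)w$ edges.

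Let $\tau$ be a sequence of at most $(t+1)w$ disjoint edges between $A$ and~$B$, together with labels from $J$ for their ends. Let $C$ be the set of these ends, in the order given by~$\tau$. We show that the indicator that $\tau$ is the greedy matching, with the labels given by $f\cup g$, is compressible. An edge $xy$ is the first edge between $X'\subseteq X$ and $Y'\subseteq Y$ if and only if
\begin{itemize}
\item $x\in X'$, and $X'_{<x}$ is anticomplete to~$Y'$; and
\item $y$ is the first neighbour of $x$ in~$Y'$.
\end{itemize}
We apply this test to each edge of~$\tau$, where $X'$ and $Y'$ are obtained by removing the ends of the earlier edges. We also test the labels, and that $X\setminus C$ is anticomplete to $Y\setminus C$. By Lemma~\ref{l-tests}, we obtain a product of a constant number of compressible functions.

If $\tau$ passes these tests, then $G[X\cup Y]$ is the union of $G[X\cup C]$ and $G[Y\cup C]$, and these graphs have exactly the vertices of $C$ in common. By Lemma~\ref{l-logic}(ii), their types determine whether $\Phi$ holds. The second type depends only on $g$ and~$\tau$. The first depends only on $f$ and~$\tau$, and it can be computed in polynomial time because $G[X\cup C]$ has treewidth at most $t+|C|$. Summing over all $\tau$, and over all pairs of types for which $\Phi$ holds, proves the lemma. \qed
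\end{proof}

\noindent
It remains to run a dynamic programme that keeps a basis of the partial solutions at each cut. This follows the rank-based approach of Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN15}.

\restated{t-meta}{For every sparse labelling problem and every fixed~$w$, the counting version and the optimization version can be solved in polynomial time if a branch decomposition of sim-width at most~$w$ is given.}

\begin{proof}
For a cut $(A,B)$, let $\mu_A(f,g)=[\,f\cup g\in{\cal S}\,]$. This is zero unless $f$ and $g$ are light. The requirement that $G[V_i]$ has no $K_{s,s}$ subgraph is a logical condition with $J=\{i\}$. So, on light labellings, $\mu_A$ is a fixed polynomial in the functions of Lemmas~\ref{l-degree} and~\ref{l-logical}. Hence $\mu_A$ is compressible, with vectors $\phi_A(f)$, say.

Root $T$ at a leaf $\delta(v_0)$. Each other node defines the side $A$ of all vertices mapped to leaves at or below it. We process these sides from the bottom up. Each of them is a single vertex or the disjoint union of two earlier sides $A_1$ and~$A_2$.

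\medskip
\noindent
\emph{Counting.} For a labelling $f$ of~$A$, let $\lambda(f)=\prod_{v\in A}\lambda(v,f(v))$. We compute a list ${\cal L}_A$ of polynomially many pairs $(f,\alpha)$, with $\alpha\in\mathbb{F}_p$, such that
\begin{equation}\label{e-list}
\sum_{(f,\alpha)\in{\cal L}_A}\alpha\,\mu_A(f,g)=\sum_{f}\lambda(f)\,\mu_A(f,g)
\end{equation}
holds in $\mathbb{F}_p$ for every labelling $g$ of $V\setminus A$. The sum on the right is over all labellings of~$A$.

If $|A|=1$, we list all pairs $(f,\lambda(f))$. Otherwise we list all pairs $(f_1\cup f_2,\alpha_1\alpha_2)$ with $(f_1,\alpha_1)\in{\cal L}_{A_1}$ and $(f_2,\alpha_2)\in{\cal L}_{A_2}$. Note that
\begin{equation}\label{e-assoc}
\mu_A(f_1\cup f_2,g)=\mu_{A_1}(f_1,f_2\cup g)=\mu_{A_2}(f_2,f_1\cup g).
\end{equation}
So applying \eqref{e-list} first for $A_1$ and then for $A_2$ gives \eqref{e-list} for~$A$. We then shorten the list, so that its size is at most the length of~$\phi_A$.

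At the end we have $A=V\setminus\{v_0\}$. We multiply the left-hand side of \eqref{e-list} by $\lambda(v_0,g(v_0))$ and sum over the $q+1$ labellings $g$ of $\{v_0\}$. This gives the answer modulo~$p$. The answer has absolute value at most $((q+1)\Lambda)^n$, where $\Lambda\geq 1$ bounds the absolute values of the weights. So we can recover it by the Chinese remainder theorem from its residues modulo the first $O(n\log((q+1)\Lambda))$ primes, all of which are polynomial in the input size.

\medskip
\noindent
\emph{Optimization.} Take $p=2$, and let the weight of a labelling $f$ of $A$ be $\sum_{v\in A}\lambda(v,f(v))$. We compute a list of labellings of $A$ with the following property: whenever $\mu_A(f,g)=1$, some listed $f'$ of at least the same weight as $f$ has $\mu_A(f',g)=1$.

If $|A|=1$, we list all labellings. Otherwise, by~\eqref{e-assoc}, the unions of members of the lists for $A_1$ and $A_2$ have this property. We scan them in order of non-increasing weight, and discard $f$ if $\phi_A(f)$ is in the span of the vectors kept so far. In that case $\mu_A(f,g)$ is a linear combination of the values $\mu_A(f',g)$ for kept labellings $f'$ of at least the same weight. If $\mu_A(f,g)=1$, then one of these values is~$1$. So the property is preserved, and the list has polynomial size. At the end we extend every listed labelling of $V\setminus\{v_0\}$ in all $q+1$ ways. We return a heaviest solution among these labellings, or report that there is none. \qed
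\end{proof}

\noindent
Corollary~\ref{c-mu} follows by converting a tree decomposition into a branch decomposition, as in~\cite{BKR23}. For a class of bounded induced matching treewidth, Yolov's algorithm~\cite{Yo18} finds in polynomial time a tree decomposition in which no bag meets all edges of an induced matching of size $w+1$, for some constant~$w$. By duplicating bags, we may assume that the tree is subcubic and that each vertex $v$ has its own leaf $\delta(v)$, whose bag contains~$v$. Repeatedly deleting all other leaves gives a branch decomposition. If an edge of $G$ crosses the cut of a tree edge~$e$, then one of its ends lies in the bags of both ends of~$e$. So this branch decomposition has sim-width at most~$w$, and Theorem~\ref{t-meta} applies.

\section{The Proof of Theorem~\ref{t-dich}}\label{s-dich}

For the hardness part we use a result of Provan and Ball.

\begin{lemma}[\cite{PB83}]\label{l-pb}
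Counting the independent sets of a bipartite graph is \sharpP-complete.
\end{lemma}

\restated{t-dich}{If every vertex of $H$ with a loop is adjacent to all vertices of~$H$, then \textsc{\#Partial $H$-Colouring} is polynomial-time solvable for every class whose sim-width is bounded and quickly computable. Otherwise it is \sharpP-hard for split graphs, even if a branch decomposition of sim-width at most~$1$ is given.}

\begin{proof}
If a vertex $r$ of $H$ has a loop and is adjacent to all vertices, then label $r$ imposes no constraint, just like label~$0$. So we may delete $r$ from $H$ and add $\lambda(v,r)$ to $\lambda(v,0)$ for every~$v$. Hence, in the first case, we may assume that $H$ has no loops. If no vertex of $H$ is left, then the answer is $\prod_v\lambda(v,0)$. Otherwise the partial $H$-colourings are the labellings that satisfy the degree condition with $D=\{0\}$ for every pair $i,j$ with $ij\notin E(H)$. This includes the pairs with $i=j$, so these labellings are sparse. Now apply Theorem~\ref{t-meta}.

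In the second case, let $r$ be a vertex with a loop, and let $r'$ be a vertex that is not adjacent to~$r$. Given a bipartite graph $G'$ with partition classes $A$ and~$B$, let $G$ be the split graph obtained by making $A$ a clique. Put $\lambda(v,0)=1$ for every~$v$, $\lambda(a,r)=1$ for $a\in A$, and $\lambda(b,r')=1$ for $b\in B$. Let all other weights be~$0$. A labelling of non-zero weight has weight~$1$, and it is determined by the set $X\subseteq A$ with label $r$ and the set $Y\subseteq B$ with label~$r'$. As $r$ has a loop and $B$ is independent, it is a partial $H$-colouring if and only if $X$ is anticomplete to~$Y$. So the answer is the number of independent sets of~$G'$, and Lemma~\ref{l-pb} gives hardness. A split graph has no induced matching with two edges, so every branch decomposition of $G$ has sim-width at most~$1$. \qed
\end{proof}

\section{Final Remarks}\label{s-final}

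We showed that the cuts of a decomposition of bounded sim-width have independence matrices of polynomial rank, and we derived a meta-theorem for counting and optimization. Our algorithms need the decomposition as part of the input, and deciding whether sim-width is at most a fixed constant can be \NP-hard~\cite{BBD25}. Can independent sets be counted in polynomial time in graphs of bounded sim-width when no decomposition is given? We do not know the answer even for bounded mim-width.

The proofs of Theorems~\ref{t-cover} and~\ref{t-rank} for one cut use the other cuts of the decomposition. For Theorem~\ref{t-cover} this cannot be avoided. Place a graph $F$ on $A$ and its complement on~$B$, and join the two copies of each vertex. Then $\cutsim(A)=1$. A family of containers for this cut gives a family of bipartitions of $V(F)$ that separates every independent set of $F$ from every clique disjoint from it. G\"o\"os~\cite{Go15} showed that such families may need superpolynomial size. In this example the independence matrix still has rank at most $|A|+1$, since a clique and an independent set share at most one vertex. Does a bound on $\cutsim(A)$ alone imply that the independence matrix of $(A,V\setminus A)$ has polynomial rank?

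Finally, the exponent $w^{O(w)}$ in Theorem~\ref{t-rank} is far from the exponent $O(w)$ that is available for mim-width. It would be interesting to know whether it can be replaced by a polynomial in~$w$.

\end{document}
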